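# Quenched linear response without uniform hyperbolicity: the response exponent is half the correlation dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_{\omega,\varepsilon}$ be the sample (random SRB) measures of a smooth family of stochastic flows on a closed manifold. Suppose that the unperturbed flow is nondegenerate and has a positive Lyapunov exponent, and let $D$ be the mean correlation dimension of its sample measures. We prove that $\varepsilon\mapsto\mu_{\omega,\varepsilon}(\phi)$ has a mean-square Taylor expansion of every order $r<D/2$. If $D>2$, Ruelle's formula holds for almost every realization of the noise, with a square-integrable constant in the error term. The exponent $D/2$ is exact for typical smooth $\phi$, unless the flow is conservative or the perturbation is a change of coordinates to first order. In particular, on surfaces, mean-square linear response holds for all perturbations if and only if the flow is conservative. The positive results need no smoothness of the noise distribution. They apply to open sets of finite tuples of diffeomorphisms on every closed manifold of dimension at least three.

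## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $\mathrm{vol}$. Let $(\Omega,\mathbb P,\sigma)$ be a two-sided Bernoulli shift. Let $f_{\omega,\varepsilon}$, $|\varepsilon|\le1$, be diffeomorphisms of $M$ that depend only on the coordinate $\omega_0$. We always assume:

**(M)** The maps $(\varepsilon,x)\mapsto f^{\pm1}_{\omega,\varepsilon}(x)$ are smooth, and each of their $C^k$ norms has finite moments of all orders.

Write $f^n_{\omega,\varepsilon}=f_{\sigma^{n-1}\omega,\varepsilon}\circ\dots\circ f_{\omega,\varepsilon}$. We omit $\varepsilon$ when it is $0$, and often omit $\omega$. The *sample measures* are
$$\mu_{\omega,\varepsilon}=\lim_{n\to\infty}(f^n_{\sigma^{-n}\omega,\varepsilon})_*\mathrm{vol}.\tag{1}$$
The quenched linear response problem asks whether $\varepsilon\mapsto\mu_{\omega,\varepsilon}(\phi)$ is differentiable, with derivative given by Ruelle's series
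$$\Psi_\omega(\phi)=\sum_{n\ge0}\int\dot f_{\sigma^{-n-1}\omega}\cdot\nabla(\phi\circ f^n_{\sigma^{-n}\omega})\,d\mu_{\sigma^{-n}\omega},\qquad \dot f_\omega=\partial_\varepsilon f_{\omega,\varepsilon}\big|_{0}\circ f_\omega^{-1}.\tag{2}$$

### Previous results

For deterministic systems, linear response holds for Axiom A attractors [R1, GL] and for some partially hyperbolic systems [Do]. It fails for transversal families of unimodal maps [BBS]. Ruelle [R2] conjectured that his series converges in spite of stable–unstable tangencies when the stable dimension of the measure is large enough.

For random systems, smoothing by the noise gives linear response for the *averaged* measure [HM], but says nothing about a fixed realization. Quenched linear response is known for:

- expanding maps [SR] and maps expanding on average [DGS];
- uniformly hyperbolic and certain partially hyperbolic maps [DS, CN, DH2];
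- intermittent maps [DGTS] and fibre contractions [AB].

Dragičević and Hafouta [DH1] proved *effective* response for nonuniformly expanding maps, meaning that the random constant in the error term has finite moments.

To our knowledge, there has been no such result for dissipative chaotic diffeomorphisms without invariant cones, and no rigorous dimension threshold. We provide both.

### Stochastic flows

Consider the flows of
$$dx=X_0^\varepsilon(x)\,dt+\sum_{i=1}^mX_i^\varepsilon(x)\circ dW^i,\tag{3}$$
where the vector fields are smooth in $(\varepsilon,x)$. Their time-one maps satisfy (M) [Ku, Ki]. Put $X_i=X_i^0$ and $Y_i=\partial_\varepsilon X_i^\varepsilon|_0$, and let $\mathfrak g$ be the Lie algebra generated by $X_1,\dots,X_m$. The unperturbed flow is *nondegenerate* if:

**(N1)** for $x\ne y$, the evaluation map $\mathfrak g\to T_xM\oplus T_yM$ is onto;

**(N2)** for each $x$, every trace-free endomorphism of $T_xM$ is the linearization of a field in $\mathfrak g$ that vanishes at $x$.

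Such a flow has no invariant cone field. It is *chaotic* if its top Lyapunov exponent $\lambda_1$ is positive; its sample measures are then random SRB measures [LY]. It is *conservative* if it almost surely preserves a fixed smooth positive density.

The perturbation is *trivial* if there is a smooth vector field $Z$ with $Y_i=[X_i,Z]$ for all $0\le i\le m$. This means that it is a change of coordinates to first order. By (N2), adding a drift $\varepsilon Y$ with $Y\not\equiv0$ is never trivial.

Define the *mean correlation dimension*
$$D=\sup\{q:\ \mathbb E\,I_q(\mu_\omega)<\infty\},\qquad I_q(\mu)=\iint\operatorname{dist}(x,y)^{-q}\,d\mu(x)\,d\mu(y),$$
and the moment Lyapunov function $\Lambda(p)=\lim_n\frac1n\log\mathbb E|Tf^nv|^p$. For a nondegenerate chaotic flow, $D$ is the unique positive solution of $\Lambda(-D)=0$. This description goes back to [LJ, BS], and we include a proof.

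The *response exponent* $\alpha(\phi)$ is the supremum of those $r$ for which some polynomial $Q$ with coefficients in $L^2(\mathbb P)$ satisfies
$$\|\mu_{\cdot,\varepsilon}(\phi)-Q(\varepsilon)\|_{L^2(\mathbb P)}=O(|\varepsilon|^r)\qquad(\varepsilon\to0).$$

**Theorem A.** *Let the unperturbed flow be nondegenerate and chaotic. Then (1) exists almost surely for each small $\varepsilon$, and the following hold.*

*(a) For every perturbation and every smooth $\phi$, $\alpha(\phi)\ge D/2$.*

*(b) If $D>2$, the series (2) converges exponentially fast, almost surely and in $L^2$. There are $c,\varepsilon_0>0$ and $U\in L^2(\mathbb P)$ such that, for almost every $\omega$, all $|\varepsilon|\le\varepsilon_0$ and all smooth $\phi$,*
$$|\mu_{\omega,\varepsilon}(\phi)-\mu_\omega(\phi)-\varepsilon\Psi_\omega(\phi)|\le U(\omega)\,\|\phi\|_{H^{d/2}}\,|\varepsilon|^{1+c}.$$

*(c) If the flow is not conservative and the perturbation is nontrivial, then*
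$$\alpha(\phi)=D/2$$
*for every $\phi$ outside a proper closed subspace $\mathcal N\subset C^\infty(M)$. The subspace $\mathcal N$ is invariant under the flow of every field in $\mathfrak g$.*

In the setting of (c), response of order $k$ therefore holds if $D>2k$ and fails if $D<2k$. If $D<2$ and $\phi\notin\mathcal N$, the difference quotients are even unbounded in $L^p$ for every $p>D$. Indeed, $X=\mu_\varepsilon(\phi)-\mu_0(\phi)$ is uniformly bounded, so $\mathbb E|X|^p\ge c\,\mathbb E X^2$ for $p\le2$.

**Corollary B (surfaces).** *Let $d=2$, and let the flow be nondegenerate and chaotic. If it is conservative, then $\varepsilon\mapsto\mu_\varepsilon(\phi)$ is differentiable at $0$ in $L^2(\mathbb P)$ for every perturbation and every smooth $\phi$. Otherwise this fails for every nontrivial perturbation and every $\phi\notin\mathcal N$.*

**Corollary C (an explicit transition).** *Consider the smooth Kraichnan flow on $\mathbb T^d$ defined in Section 6, with compressibility $0<\wp<\min(1,d/4)$. Add any drift $\varepsilon Y$ with $Y\not\equiv0$. Then every nonconstant smooth $\phi$ has*
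$$\alpha(\phi)=\frac{d-4\wp}{2(1+2\wp)}.$$
*For $d=3$, mean-square linear response holds if $\wp<1/8$ and fails if $\wp>1/8$.*

### General random diffeomorphisms

Write $\dot T^*M=T^*M\setminus0$. For $z=(x,\xi)\in\dot T^*M$, put
$$z_n=(x_n,\xi_n)=\big(f^nx,(T_xf^n)^{-\top}\xi\big),\qquad w^s_n(z)=|\det T_xf^n|^{-1}|\xi_n|^{-2s},$$
$$\Gamma(s)=\lim_{n\to\infty}\frac1n\log\max_{z\in S^*M}\mathbb E\,w_n^s(z).$$
The limit exists by submultiplicativity, and $\Gamma$ is convex. We need only a qualitative mixing assumption:

**(Mix)** For all smooth $\phi,u$ with $\int u\,d\mathrm{vol}=0$, we have $\int(\phi\circ f^n)\,u\,d\mathrm{vol}\to0$ in probability.

**Theorem D.** *Assume (M) and (Mix), and suppose that $\Gamma<0$ on $[s_0,s_1]$. Put $r=s_1-s_0>0$, and let $k$ be the largest integer less than $r$. Then (1) exists almost surely for each small $\varepsilon$. There are $\mu^{(j)}\in L^2(\Omega;H^{-s_0-j})$, with $\mu^{(0)}=\mu_0$, such that*
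$$\nu_\varepsilon=\mu_\varepsilon-\sum_{j=0}^k\varepsilon^j\mu^{(j)}\quad\text{satisfies}\quad\mathbb E\|\nu_\varepsilon\|^2_{H^{-s_1}}\le C|\varepsilon|^{2r}.$$

*If $r>1$, then $\mu^{(1)}$ is given by (2), which converges exponentially fast almost surely and in $L^2$. In this case (1) exists almost surely for all $|\varepsilon|\le\varepsilon_0$ simultaneously, and*
$$\sup_{0<|\varepsilon|\le\varepsilon_0}|\varepsilon|^{-r'}\|\nu_\varepsilon\|_{H^{-s_1}}\in L^2(\mathbb P)\qquad\text{for every }r'<r.$$

**Corollary E (finitely many maps).** *Let $d\ge3$ and $1<r<d/2$. Every finite list of diffeomorphisms of $M$ can be extended to a finite tuple with the following property. Every $C^\infty$-nearby tuple, with uniform probabilities, satisfies the hypotheses of Theorem D with $s_1-s_0=r$.*

The prescribed maps may have sinks or homoclinic tangencies. Taking expectations also gives annealed response, although the noise is discrete.

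### Scope and methods

The failure of response is proved in $L^p$, not almost surely. We do not decide differentiability when $D=2<d$. We assume independence, so our results do not contain those of [DH1]. Ruelle's conjecture for a single diffeomorphism is not addressed.

The transfer operator contracts in mean square on $H^{-s}$ for $(d-D)/2<s<d/2$. Each derivative in $\varepsilon$ costs one Sobolev derivative, and this interval has length $D/2$. For sharpness, we use expansion on $H^{-s}$ for $s>d/2$ and take a semiclassical limit at frequency $1/\varepsilon$.

Averaging Sobolev symbols is an idea from [Ts, BFP, DD]; see [ACF] for a related stability theory. The perturbation step is in the style of [GL]. Bedrossian, Flynn and Punshon-Smith [BFP] proved mean-square contraction in the conservative case for small $s>0$, and asked whether $s$ can approach $d/2$, as it does in the self-similar model of [CDG]. Our proof answers this affirmatively for nondegenerate flows (3).

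## 2. The transfer operator on adapted distributions

Let $P=(1-\Delta)^{1/2}$ and $\|u\|_{-s}=\|P^{-s}u\|_{L^2}$. We identify functions with distributions using $\mathrm{vol}$, and put $(g_*u)(\phi)=u(\phi\circ g)$.

The norm of $g_*$ on $H^{-s}$ is bounded by a polynomial in finitely many $C^k$ norms of $g^{\pm1}$. It tends to $1$ as $g\to\mathrm{id}$ in $C^\infty$. Both facts follow from the chain rule and duality when $s$ is an even integer, and by interpolation in general.

Let $\mathcal H^{-s}$ be the Hilbert space of $H^{-s}$-valued random variables that *depend only on $(\omega_j)_{j<0}$* and have finite norm
$$[u]_{-s}=\big(\mathbb E\|u\|_{-s}^2\big)^{1/2}.$$
Let $\mathcal H_0^{-s}$ be the subspace on which $u(1)=0$ almost surely. Define
$$(\mathcal L_\varepsilon u)(\omega)=(f_{\sigma^{-1}\omega,\varepsilon})_*\,u(\sigma^{-1}\omega),\qquad\mathcal L=\mathcal L_0.$$
In $\mathcal L_\varepsilon^nu$, the diffeomorphism is independent of the distribution on which it acts. So mean-square inequalities for deterministic $u$ extend to $\mathcal H^{-s}$ by conditioning. In particular, $\mathcal L_\varepsilon$ is bounded on every $\mathcal H^{-s}$.

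The operator $\partial_\varepsilon^j(f_{\omega,\varepsilon})_*$ is $(f_{\omega,\varepsilon})_*$ composed with a differential operator of order $j$. Hence $\mathcal B_j=\frac1{j!}\partial^j_\varepsilon\mathcal L_\varepsilon|_0$ maps $\mathcal H^{-s}$ boundedly into $\mathcal H_0^{-s-j}$ for $j\ge1$. Put $\mathcal R_{j,\varepsilon}=\mathcal L_\varepsilon-\sum_{i=0}^j\varepsilon^i\mathcal B_i$. Its values have zero mass, and Taylor's formula and interpolation give
$$[\mathcal R_{j,\varepsilon}u]_{-s-\tau}\le C|\varepsilon|^\tau[u]_{-s},\qquad j\le\tau\le j+1.\tag{4}$$

Call a family of random diffeomorphisms $g_\varepsilon$ *convergent* if $g_\varepsilon\to g_0$ in $C^\infty$ almost surely, and each $C^k$ norm of $g_\varepsilon^{\pm1}$ is bounded in each $L^p$, $p<\infty$, uniformly in $\varepsilon$. Here $\varepsilon$ may also range over a sequence.

**Lemma 1.** *Let $g_\varepsilon$ be convergent, and suppose that*
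$$a<\mathbb E\big[|\det T_xg_0|^{-1}|(T_xg_0)^{-\top}\xi|^{-2s}\big]<b\quad\text{on }S^*M.$$
*Then there is a finite-rank projection $\Pi=\mathbf 1_{[1,R]}(P)$ such that, for all small $\varepsilon$ and all deterministic $u\in\ker\Pi$,*
$$a\|u\|_{-s}^2\le\mathbb E\|g_{\varepsilon*}u\|_{-s}^2\le b\|u\|_{-s}^2.$$

*Proof.* Otherwise the conclusion fails along some $\varepsilon_j\to0$ and unit vectors $u_j\rightharpoonup0$ in $H^{-s}$. Along a subsequence, $P^{-s}u_j$ has a microlocal defect measure $\mathfrak m$, which is a probability measure on $S^*M$ [Gé].

For a fixed diffeomorphism $g$, the operator $g^*P^{-2s}g_*$ is pseudodifferential, with principal symbol $w_g=|\det T_xg|^{-1}|(T_xg)^{-\top}\xi|^{-2s}$. Therefore $\|g_*u_j\|^2_{-s}\to\int w_g\,d\mathfrak m$. The norms of $(g_{\varepsilon_j}g_0^{-1})_*^{\pm1}$ tend to $1$, so
$$\|g_{\varepsilon_j*}u_j\|_{-s}^2\to\int w_{g_0}\,d\mathfrak m\quad\text{almost surely}.$$
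By uniform integrability, the expectations converge to $\int\mathbb Ew_{g_0}\,d\mathfrak m\in(a,b)$. This is a contradiction. ∎

**Proposition 2.** *If (Mix) holds and $\Gamma(s)<0$, there are $C$ and $\theta<1$ such that, for all small $\varepsilon$,*
$$[\mathcal L_\varepsilon^nu]_{-s}\le C\theta^n[u]_{-s}\qquad(u\in\mathcal H_0^{-s},\ n\ge0).$$
*It suffices here that the family $f_\varepsilon$ be convergent.*

*Proof.* All norms have index $-s$. Choose $n_0$ with $\max_{S^*M}\mathbb Ew^s_{n_0}<1/4$, and put $\mathcal T_\varepsilon=\mathcal L_\varepsilon^{n_0}$. Lemma 1 gives $\Pi$ with $[\mathcal T_\varepsilon(1-\Pi)u]\le\frac12[u]$. Thus
$$[\mathcal T_\varepsilon u]\le\tfrac12[u]+C[\Pi u].\tag{5}$$
If $u$ is deterministic and smooth with zero mass, then $[\Pi\mathcal T_0^nu]\to0$ by (Mix) and bounded convergence. By (5), $[\mathcal T_0^nu]\to0$.

Let $a_n(\varepsilon)$ and $c_n(\varepsilon)$ be the suprema of $[\mathcal T^n_\varepsilon u]$ and $[\mathcal T^n_\varepsilon\Pi u]$ over deterministic unit vectors $u$ of zero mass. By conditioning, $a_n(\varepsilon)$ is the norm of $\mathcal T_\varepsilon^n$ on $\mathcal H_0^{-s}$. Since $\Pi$ has finite rank and preserves mass, $c_n(0)\to0$. For fixed $n$, $c_n(\varepsilon)\to c_n(0)$ as $\varepsilon\to0$.

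Splitting $u=\Pi u+(1-\Pi)u$ gives $a_n\le c_n+\frac12a_{n-1}$. Hence
$$a_n(\varepsilon)\le2^{-n}+\sum_{i=1}^n2^{i-n}c_i(\varepsilon).$$
For one large $n$, this is less than $1/2$ for all small $\varepsilon$. Submultiplicativity finishes the proof. ∎

**Lemma 3.** *Suppose that $\min_{S^*M}\mathbb Ew_n^s>4$ for some $n$. For each $N$ there is $C$ such that, for all small $\varepsilon$ and all $u\in\mathcal H^{-s}$,*
$$[u]_{-s}\le C[(1-\mathcal L_\varepsilon)u]_{-s}+C[u]_{-N}.$$

*Proof.* Lemma 1, applied to $(1-\Pi)u$, gives $[\mathcal L_\varepsilon^nu]_{-s}\ge2[u]_{-s}-C[u]_{-N}$. Telescoping gives $[\mathcal L_\varepsilon^nu]_{-s}\le[u]_{-s}+C[(1-\mathcal L_\varepsilon)u]_{-s}$. Combine the two. ∎

## 3. Proof of Theorem D

Apply Proposition 2 at $s=s_0,s_0+1,\dots,s_0+k$ and $s_1$. On the corresponding spaces $\mathcal H_0^{-s}$, the inverses $(1-\mathcal L_\varepsilon)^{-1}$ are bounded uniformly for $\varepsilon$ in an interval $I=[-\varepsilon_0,\varepsilon_0]$.

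Put $d_n(\varepsilon)=\mathcal L^n_\varepsilon(\mathcal L_\varepsilon-1)\mathrm{vol}$. Then $[d_n]_{-s_0}\le C\theta^n$. So
$$\mu_\varepsilon=\lim_n\mathcal L_\varepsilon^n\mathrm{vol}=\mathrm{vol}+\sum_nd_n(\varepsilon)$$
exists in $\mathcal H^{-s_0}$ and almost surely. It is a random probability measure, and it is the only fixed point of $\mathcal L_\varepsilon$ in $\mathcal H^{-s_0}$ with mass one.

Define recursively
$$\mu^{(j)}=(1-\mathcal L)^{-1}\sum_{i=1}^j\mathcal B_i\mu^{(j-i)}\in\mathcal H_0^{-s_0-j},\qquad1\le j\le k.$$
Then $\mu^{(j)}=\sum_{i=0}^j\mathcal B_i\mu^{(j-i)}$, and consequently
$$(1-\mathcal L_\varepsilon)\nu_\varepsilon=\sum_{j=0}^k\varepsilon^j\mathcal R_{k-j,\varepsilon}\,\mu^{(j)}.\tag{6}$$
By (4) with $\tau=r-j$, every term on the right is $O(|\varepsilon|^r)$ in $\mathcal H_0^{-s_1}$. This proves the mean-square expansion. The same argument gives an expansion about every point of $I$, with uniform constants.

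Now let $r>1$. The series $\mu^{(1)}=\sum_n\mathcal L^n\mathcal B_1\mu_0$ is exactly (2). Its terms decay exponentially in $L^2$, and hence almost surely.

The Leibniz rule and Proposition 2 give $[\partial_\varepsilon d_n]_{-s_1}\le C(n+1)\theta^n$. So $\sum d_n$ converges absolutely in $L^2(\Omega;H^1(I;H^{-s_1}))$. In particular, it almost surely converges uniformly on $I$.

On the segment from $0$ to $\varepsilon$, the Taylor polynomials based at $0$ and at $\varepsilon$ differ by $O(|\varepsilon|^r)$. They have degree at most $k$, so their derivatives differ there by $O(|\varepsilon|^{r-1})$. Thus $[\partial_\varepsilon\nu_\varepsilon]_{-s_1}\le C|\varepsilon|^{r-1}$. For $J=\pm\varepsilon_0[2^{-l-1},2^{-l}]$ we obtain
$$\mathbb E\sup_J\|\nu_\varepsilon\|^2_{-s_1}\le\frac2{|J|}\int_J[\nu_\varepsilon]_{-s_1}^2\,d\varepsilon+2|J|\int_J[\partial_\varepsilon\nu_\varepsilon]_{-s_1}^2\,d\varepsilon\le C2^{-2lr}.$$
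Multiply by $2^{2lr'}$ and sum over $l$. ∎

## 4. Nondegenerate flows

We use the following standard facts. The first two concern a nonexplosive Stratonovich equation with complete smooth drift $V_0$ and complete smooth diffusion fields $V_1,\dots,V_m$. Let $G$ be the group generated by the flows of $V_1,\dots,V_m$.

**(S1)** The support of the law at time $T>0$, started from $z$, contains $g_2e^{tV_0}g_1e^{(T-t)V_0}z$ for all $g_1,g_2\in G$ and $0\le t\le T$. This is the support theorem [SV], applied with fast controls.

**(S2)** Suppose that $V_1,\dots,V_m$ are bracket generating and the manifold is connected. Then $G$ is transitive (Chow's theorem), and the transition probabilities have smooth densities. If the manifold is also compact, then for smooth functions $c_i$ the semigroup generated by $\frac12\sum_{i\ge1}(V_i+c_i)^2+V_0+c_0$ has a smooth, strictly positive kernel [Hö, Bo].

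**(S3)** For a nondegenerate flow, $\Lambda$ is convex and real analytic, with $\Lambda(0)=0$ and $\Lambda'(0)=\lambda_1$ [BS].

By (N1) and (N2), fact (S2) applies to the lifts of (3) to $M^{(2)}=\{(x,y):x\ne y\}$, to $TM\setminus0$, to $\dot T^*M$, and to the two sphere bundles. All of these are connected because $d\ge2$.

**Lemma 4.** *For a nondegenerate flow and all real $s,p$,*
$$\mathbb Ew_n^s(z)\asymp e^{n\Gamma(s)},\qquad\mathbb E|Tf^nv|^p\asymp e^{n\Lambda(p)},$$
*uniformly in $n$, $z\in S^*M$ and $v\in SM$. Moreover, $\Gamma(s)=\Lambda(2s-d)$.*

*Proof.* Write $\hat z=(x,\xi/|\xi|)$. By (S2), the operator $Q\psi(z)=\mathbb E[w_1^s(z)\psi(\hat z_1)]$ on $S^*M$ has a kernel between two positive constants. So $\max Q^n1\le C\min Q^n1$. The maximum is submultiplicative and the minimum is supermultiplicative, so $e^{n\Gamma(s)}$ lies between them. The same argument applies on $SM$.

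For an invertible matrix $A$ we have the classical identity
$$\int_{S^{d-1}}|Av|^{2s-d}\,dv=|\det A|^{-1}\int_{S^{d-1}}|A^{-\top}\xi|^{-2s}\,d\xi.$$
For $0<s<d/2$, it follows from Parseval's formula for $|x|^{2s-d}$ and $e^{-|A^{-1}x|^2/2}$; the constant is found by taking $A=I$. Both sides are entire in $s$, so it holds for all $s$. Apply it to $A=T_xf^n$ and take expectations. ∎

Assume now that the flow is also chaotic. Jensen's inequality gives $\int|\det Tf^n|^{-1}d\mathrm{vol}\ge1$, so $\Lambda(-d)=\Gamma(0)\ge0$. By (S3), there is a unique $D_*\in(0,d]$ with $\Lambda(-D_*)=0$. Put $s_*=(d-D_*)/2$. Then
$$\Gamma<0\ \text{ on }(s_*,d/2),\qquad\Gamma(d/2)=0,\qquad\Gamma>0\ \text{ outside }[s_*,d/2].\tag{7}$$
In particular, Lemma 3 applies for every $s>d/2$.

For $0<s<d/2$, the kernel of $P^{-2s}$ is comparable to $\operatorname{dist}^{2s-d}$. So for probability measures,
$$\|\mu\|_{-s}^2\asymp I_{d-2s}(\mu).\tag{8}$$

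**Proposition 5.** *A nondegenerate chaotic flow satisfies (Mix), and $D=D_*$. It is conservative if and only if $D=d$.*

*Proof. Mixing.* Take $s\in(s_*,d/2)$. Inequality (5) did not use (Mix), and $\Pi$ is bounded on probability measures. Thus (5) and (8) give $\sup_t\mathbb E I_{d-2s}(f^t_*\mathrm{vol})<\infty$.

The laws of the two-point motion started from $\mathrm{vol}\otimes\mathrm{vol}$ are therefore tight on $M^{(2)}$. So this motion has a stationary probability measure on $M^{(2)}$. It is strong Feller and irreducible by (S1) and (S2). By Doob's theorem [DZ, §4.2], $\mathbb E[\phi(f^nx)\phi(f^ny)]$ converges, for $x\ne y$, to a limit independent of $(x,y)$. Integrating against $u(x)u(y)$ proves (Mix).

*Dimension.* Theorem D now gives $\mu_0\in\mathcal H^{-s}$ for $s>s_*$. So $D\ge D_*$ by (8). Also $D\le d$, since $I_q$ is infinite on every probability measure when $q>d$.

Suppose that $D>D_*$, so that $\Lambda(-D)>0$. Choose $n$, and then a small $\tau>0$, such that
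$$\mathbb E\min\big(|Tf^nv|^{-D-\tau},|Tf^nv|^{-D+\tau}\big)\ge3\qquad(v\in SM).$$
The measure $\pi=\mathbb E[\mu_\omega\otimes\mu_\omega]$ is stationary for the two-point motion and is carried by $M^{(2)}$. For $K>0$, the function
$$\Phi_K=\min(\operatorname{dist}^{-D-\tau},K\operatorname{dist}^{-D+\tau})$$
is $\pi$-integrable. With $\varrho=\operatorname{dist}(f^nx,f^ny)/\operatorname{dist}(x,y)$, we have
$$\Phi_K(f^nx,f^ny)\ge\Phi_K(x,y)\min(\varrho^{-D-\tau},\varrho^{-D+\tau}).$$
By Fatou's lemma and compactness of $SM$, there is $\delta>0$, independent of $K$, such that $\mathbb E\Phi_K(f^nx,f^ny)\ge2\Phi_K(x,y)$ when $\operatorname{dist}(x,y)<\delta$. Stationarity gives
$$\int_{\operatorname{dist}<\delta}\Phi_K\,d\pi\le\int_{\operatorname{dist}\ge\delta}\Phi_K\,d\pi\le\delta^{-D-\tau}.$$
Letting $K\to\infty$ yields $\mathbb EI_{D+\tau}(\mu_\omega)<\infty$, a contradiction.

*Conservativity.* For a conservative flow, $|\det Tf^n|$ lies between two positive constants. So $\Gamma(0)=0$ and $D=d$.

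Conversely, suppose that $\Gamma(0)=0$, and let $\rho$ be the smooth positive stationary density on $M$. A change of variables and Lemma 4 give $[\mathcal L^nu]_0\asymp[u]_0$. The variables $\mathcal L^n(\mathcal L\rho-\rho)$ are martingale differences, so they are orthogonal. Their partial sums $\mathcal L^n\rho-\rho$ are bounded in $\mathcal H^0$. Hence $\mathcal L\rho=\rho$. The same argument applies with any time step. ∎

Parts (a) and (b) of Theorem A now follow from Theorem D, because the interval $(s_*,d/2)$ has length $D/2$. We record that
$$\mu^{(j)}\in\mathcal H^{-s-j}\qquad(s>s_*,\ 0\le j<D/2).\tag{9}$$
If the flow is not conservative, then $s_*>0$, and (8) gives
$$\mu_0\notin\mathcal H^{-s}\qquad(s<s_*).\tag{10}$$

## 5. Sharpness

In this section the flow is nondegenerate, chaotic and not conservative, and the perturbation is nontrivial.

### The phase shift

Define
$$S_t(z)=\xi_t\big(\partial_\varepsilon f^t_\varepsilon(x)\big|_0\big).$$
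This is the phase shift that the perturbation gives to a wave packet of frequency $\xi/\varepsilon$. It is an additive cocycle, linear in $\xi$, and it satisfies
$$dS_t=\xi_t(Y_0)\,dt+\sum_{i\ge1}\xi_t(Y_i)\circ dW^i.$$

**Lemma 6.** *For every $z\in\dot T^*M$, the law of $(z_1,S_1(z))$ has full support in $\dot T^*M\times\mathbb R$.*

*Proof.* Let $\tilde X$ denote the cotangent lift of a field $X$. It satisfies $\tilde X(\xi(Z))=\xi([X,Z])$. The process $(z_t,S_t)$ is driven by the complete fields $V_i=\tilde X_i+\xi(Y_i)\partial_S$.

The corresponding group $G$ is transitive on the base $\dot T^*M$. It commutes with translations in $S$ and with the dilations $(x,\xi,S)\mapsto(x,\lambda\xi,\lambda S)$. Therefore $\{c:(z,c)\in G(z,0)\}$ is a subgroup of $\mathbb R$ that is independent of $z$ and invariant under dilations. If it is $\mathbb R$, then $G$ is transitive, and (S1) proves the lemma.

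Otherwise it is $\{0\}$. By the orbit theorem [Su], each orbit is an immersed submanifold. Its projection to $\dot T^*M$ is a bijective submersion. So the orbits are the graphs $S=F(z)+\text{const}$ for a smooth function $F$, and $\tilde X_iF=\xi(Y_i)$ for $i\ge1$.

Taking brackets shows that $\tilde XF$ is linear in $\xi$ for every $X\in\mathfrak g$. By (N2), in linear coordinates on a fibre, $\xi_j\,\partial F/\partial\xi_i$ is linear for $i\ne j$. It vanishes where $\xi_j=0$, so it is a constant multiple of $\xi_j$. Hence $F=\xi(Z(x))+\psi(x)$ for smooth $Z$ and $\psi$. The equations for $F$ now say that $\psi$ is constant and that $Y_i=[X_i,Z]$ for $i\ge1$.

By nontriviality, $Y=Y_0-[X_0,Z]\not\equiv0$. The $G$-orbits are the level sets of $S-\xi(Z)$, and $V_0(S-\xi(Z))=\xi(Y)$. For small $t>0$, the increment of $S-\xi(Z)$ under $e^{tV_0}$ is thus a function of the starting point that is linear in $\xi$ and not identically zero. So it takes every real value. In (S1), choose $g_1$ to reach any given orbit, and $g_2$ to reach any given point on it. ∎

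**Lemma 7.** *Let $d/2<s\le(d+1)/2$, and let $p\ge0$ be a continuous function on $\mathbb R$ that is not identically zero. Then, for every $z\in\dot T^*M$,*
$$\mathbb E\big[w_n^s(z)\,p(S_n(z))\big]\to\infty.$$

*Proof.* Put $\beta=2s-d\in(0,1]$. Then
$$|S_n|^\beta\le\sum_{j<n}|\xi_j|^\beta\,|S_1(\sigma^j\omega,\hat z_j)|^\beta,\qquad w_j^s\,|\xi_j|^\beta=w_j^{d/2}.$$
By (M), $\mathbb E[w_1^s|S_1|^\beta]$ is bounded on $S^*M$. The Markov property at times $j$ and $j+1$, Lemma 4 and (7) give
$$\mathbb E[w_n^s|S_n|^\beta]\le C\sum_{j<n}\mathbb E[w_j^{d/2}]\,e^{(n-j-1)\Gamma(s)}\le C|\xi|^{-d}e^{n\Gamma(s)}.$$
On the other hand, $\mathbb Ew_n^s\ge c|\xi|^{-d-\beta}e^{n\Gamma(s)}$. So for $\eta>0$,
$$\mathbb E\big[w_n^s\mathbf 1_{|S_n|\le\eta}\big]\ge\big(c|\xi|^{-\beta}-C\eta^{-\beta}\big)|\xi|^{-d}e^{n\Gamma(s)}\ge e^{n\Gamma(s)},\tag{11}$$
provided $|\xi|$ is smaller than some $\delta(\eta)>0$.

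Choose an interval $[a-2\eta,a+2\eta]$ on which $p>0$. By Lemma 6, the event $\{|S_1-a|<\eta,\ |\xi_1|<\delta(\eta)\}$ has positive probability. Restrict to this event and apply (11) from time $1$ on. ∎

### No expansion of order greater than $D/2$

Put $k=\lfloor D/2\rfloor$. From now on $h$ ranges over small numbers of the form $2^{-l}$. Set
$$\gamma_h=\mu_h-\sum_{j<k}h^j\mu^{(j)}.$$

**Proposition 8.** *Let $D/2<r<k+1$ and $N>d/2$. There is no $b\in\mathcal H^{-N}$ with $[\gamma_h-h^kb]_{-N}=O(h^r)$.*

*Proof.* Suppose that there is. Put $b_j=\mu^{(j)}$ for $j<k$, $b_k=b$, and $\nu_h=\mu_h-\sum_{j\le k}h^jb_j$. Let $\mathcal B_i^{(n)}$ be the Taylor coefficients of $\mathcal L_\varepsilon^n$. Expanding $\mu_h=\mathcal L_h^n\mu_h$ in $\mathcal H^{-N-k-1}$ gives $b_j=\sum_{i\le j}\mathcal B_i^{(n)}b_{j-i}$. Hence
$$(1-\mathcal L_h)\nu_h=\sum_{j\le k}h^j\mathcal R_{k-j,h}b_j,\qquad\nu_h=\mathcal L_h^n\mu_h-\sum_{i+j\le k}h^{i+j}\mathcal B_i^{(n)}b_j.\tag{12}$$

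**Step 1: $b_j\in\mathcal H^{-s-j}$ for all $s>s_*$ and $j\le k$.** For $j<D/2$, this follows from (9) and uniqueness of Taylor coefficients.

The remaining case is $j=k=D/2$, in which $s_*+k=d/2$. Fix $s'>d/2$. By (4), (9), and (6) with $k-1$ in place of $k$, the family $h^{-k}(1-\mathcal L_h)\gamma_h$ is bounded in $\mathcal H^{-s'}$. The family $h^{-k}\gamma_h$ is bounded in $\mathcal H^{-N}$. By Lemma 3, it is bounded in $\mathcal H^{-s'}$. So its limit $b_k$ belongs to that space.

**Step 2: choice of scales.** Choose $\zeta\in(D/2,r)$ with $\zeta\le(D+1)/2$, and put $s=s_*+\zeta$. Then $d/2<s\le(d+1)/2$. Choose $0<\eta<s_*$ with $k<\zeta-\eta$ and $\zeta+\eta<r$.

For $i\ge0$, let
$$\Pi_i=\mathbf 1_{[2^i,2^{i+1})}(P),\qquad e_i=\sum_{j\le k}2^{-ij}[\Pi_ib_j]_0,\qquad a_i=\log_2e_i-s_*i.$$
We have $b_0=\mu_0$, so Step 1 and (10) give $\limsup a_i/i=0$.

We use the classical device of Pólya peaks. Given $L$, let $l$ maximize $a_i-\eta|i-L|$ over $i\ge0$. Then $a_i\le a_l+\eta|i-l|$ for every $i$. If $L\to\infty$ with $a_L=o(L)$, then $l\to\infty$.

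Restrict to these values $h=2^{-l}$, and write $e=e_l$. With $y=2^ih$, we have
$$e_i\le e\,y^{s_*}\max(y^\eta,y^{-\eta})\qquad(i\ge0).\tag{13}$$
Since $e_0\ge1$, this implies $h^se\ge h^{\zeta+\eta}\ge h^r$.

Apply (4) with $\tau=k-j$ and with $\tau=k-j+1$. Together with (13), this gives
$$[h^j\mathcal R_{k-j,h}\Pi_ib_j]_{-s}\le Ch^se\,\min(y^k,y^{k+1})\,y^{-\zeta}\max(y^\eta,y^{-\eta}).$$
The sum over dyadic $y$ converges. By (12) and Lemma 3,
$$[\nu_h]_{-s}\le Ch^se+Ch^r\le Ch^se.\tag{14}$$

**Step 3: the semiclassical limit.** Put $v^\star=\mu_h/e$, and $v^j=h^jb_j/e$ for $0\le j\le k$. By (13),
$$[(1+hP)^{-s}v^j]_0\le C\sum_{y\in2^{\mathbb Z}}(1+y)^{-s}y^{j+s_*}\max(y^\eta,y^{-\eta})<\infty,$$
uniformly in $h$. By (14), the same holds for $v^\star=\nu_h/e+\sum_jv^j$.

Regard these as distributions on $M$ with values in $L^2(\mathbb P)$. Along a subsequence, they have a joint semiclassical measure [Zw, Chapters 5 and 14]. That is, there are a Radon measure $\mathfrak m$ on $T^*M$ and positive semidefinite Hermitian matrices $H(z)$ of trace one such that
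$$\mathbb E\langle Av^\iota,v^{\iota'}\rangle\to\int a\,H_{\iota\iota'}\,d\mathfrak m,\qquad\iota,\iota'\in\{\star,0,\dots,k\}.\tag{15}$$
Here $A$ is any compactly microlocalized semiclassical pseudodifferential operator, and $a$ is its principal symbol. Since $\sum_j[\Pi_lv^j]_0=1$, the measure $\mathfrak m$ charges $\{1\le|\xi|\le2\}$.

Fix $n$, and condition on the maps $g_\varepsilon=f^n_{\omega,\varepsilon}$. They are independent of the $v^\iota(\omega)$. Write $g_\varepsilon=g_0\circ\kappa_\varepsilon$ and $K_i=\frac1{i!}\partial_\varepsilon^i\kappa_{\varepsilon*}|_0$. The second identity in (12) becomes
$$e^{-1}\nu_h(\sigma^n\omega)=g_{0*}\Big(\kappa_{h*}v^\star-\sum_{i+j\le k}h^iK_iv^j\Big).$$
Let $\chi\in C_c^\infty(0,\infty)$ satisfy $0\le\chi(y)\le y^{-s}$. We identify three symbols, using $\xi(\partial_\varepsilon\kappa_\varepsilon(x)|_0)=S_n(x,\xi)$.

- The operator $g_0^*\chi(hP)^2g_{0*}$ is compactly microlocalized, with principal symbol $|\det T_xg_0|^{-1}\chi(|\xi_n|)^2$.
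- The operator $h^iK_i$ is a semiclassical differential operator, with principal symbol $(-\mathrm iS_n)^i/i!$.
- Composing a compactly microlocalized operator on either side with $\kappa_{h*}$ gives another such operator, and multiplies the principal symbol by $e^{-\mathrm iS_n}$. For its adjoint $\kappa_h^*$, the factor is $e^{\mathrm iS_n}$.

To see the last point, note that in a chart $\kappa_h^*\mathrm{Op}_h(a)$ has left symbol $e^{\mathrm i(\kappa_h(x)-x)\cdot\xi/h}a(\kappa_h(x),\xi)$. This is compactly supported and smooth up to $h=0$. The other cases follow by replacing $\kappa_h$ with its inverse, inserting a Jacobian $1+O(h)$, and taking adjoints.

Define
$$q_\star(S)=e^{-\mathrm iS},\qquad q_j(S)=-\sum_{i\le k-j}\frac{(-\mathrm iS)^i}{i!},\qquad p_z(S)=\sum_{\iota,\iota'}H_{\iota\iota'}(z)\,q_\iota(S)\overline{q_{\iota'}(S)}.$$
By (15), the conditional expectation of $e^{-2}\|\chi(hP)\nu_h(\sigma^n\omega)\|_{L^2}^2$ converges to
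$$\int|\det T_xg_0|^{-1}\chi(|\xi_n|)^2\,p_z(S_n(z))\,d\mathfrak m(z).$$
By (14), the full expectation is bounded by a constant independent of $h$, $n$ and $\chi$. Apply Fatou's lemma, and then let $\chi(y)$ increase to $y^{-s}$. We obtain
$$\int_{\dot T^*M}\mathbb E\big[w_n^s(z)\,p_z(S_n(z))\big]\,d\mathfrak m(z)\le C\qquad\text{for all }n.\tag{16}$$

The functions $q_\iota$ are linearly independent, and $H(z)$ is nonzero and positive semidefinite. So each $p_z$ is nonnegative and not identically zero. By Lemma 7, the integrand in (16) tends to infinity at every $z$. Since $\mathfrak m(\dot T^*M)>0$, this contradicts Fatou's lemma. ∎

### Proof of Theorem A(c)

Put $N=d/2+k+1$ and $\delta_h=\gamma_{2h}-2^k\gamma_h$. Suppose that $[\delta_h]_{-N-1}=O(h^r)$ for some $r\in(D/2,k+1)$. Then $h^{-k}\gamma_h$ converges in $\mathcal H^{-N-1}$ at rate $h^{r-k}$, which Proposition 8 excludes. So there is a sequence $h\to0$ along which
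$$[\delta_h]_{-N-1}\ge h^{D/2+o(1)}.\tag{17}$$
Along this sequence, put $u_h=\delta_h/[\delta_h]_{-N-1}$.

For real $t>0$, define $\mathcal L_\varepsilon^t$ using the time-$t$ flow. It commutes with $\mathcal L_\varepsilon$, so it fixes $\mu_\varepsilon$. Fix $r\in(D/2,k+1)$. Theorem D gives $[\gamma_h]_{-d/2}=O(h^{r-1})$. Consider the identity
$$(1-\mathcal L^t_h)\gamma_h=(\mathcal L_h^t-1)\sum_{j<k}h^j\mu^{(j)}.$$
In $\mathcal H^{-N}$, the right side is a polynomial in $h$ of degree at most $k$, plus $O(h^{k+1})$. The left side is $O(h^{r-1})$, so the polynomial has the form $c_th^k$. Also $[(\mathcal L_h^t-\mathcal L^t)\gamma_h]_{-N}=O(h^r)$. The terms $c_th^k$ cancel in $\delta_h$, so
$$[(1-\mathcal L^t)\delta_h]_{-N}=O(h^r).$$
By (17), $[(1-\mathcal L^t)u_h]_{-N}\to0$. By Lemma 3, $[u_h]_{-N}$ is bounded.

Pass to a subsequence along which $K(\phi)=\lim\mathbb E[u_h(\phi)^2]$ exists for every $\phi\in H^N$. Then $K$ is a bounded nonnegative quadratic form on $H^N$. It is nonzero: $[u_h]_{-N}$ is bounded, so a fixed finite set of eigenfunctions of $P$ carries at least half of $[u_h]^2_{-N-1}=1$. Thus
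$$\mathcal N=\{\phi\in C^\infty(M):K(\phi)=0\}$$
is a proper closed subspace.

Suppose that $\alpha(\phi)>D/2$. By uniqueness of Taylor coefficients, $\|\delta_h(\phi)\|_{L^2}=O(h^{r'})$ for some $r'>D/2$. By (17), $\phi\in\mathcal N$. Together with part (a), this proves that $\alpha(\phi)=D/2$ for $\phi\notin\mathcal N$.

It remains to prove the invariance of $\mathcal N$. Dominated convergence gives $K(\phi)=\mathbb E\,K(\phi\circ f^t)$. So if $\phi\in\mathcal N$, then $\phi\circ f^t\in\mathcal N$ almost surely. By the Cameron–Martin theorem, this remains true after adding the drift $(\tau/t)X_i$, for any $\tau\in\mathbb R$ and $i\ge1$.

By Brownian scaling, the resulting time-$t$ map has the law of the time-one map of
$$dx=(\tau X_i+tX_0)\,du+\sqrt t\sum_{j\ge1}X_j\circ dW^j.$$
This map tends to $e^{\tau X_i}$ in $C^\infty$ as $t\to0$. Hence $\phi\circ e^{\tau X_i}\in\mathcal N$. The product formulas for the flows of sums and brackets extend the invariance to all of $\mathfrak g$. ∎

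## 6. Proofs of the corollaries

**Corollary B.** If the flow is not conservative, then $D<2$ by Proposition 5, and Theorem A(c) applies.

If it preserves a smooth density $\rho$, then $\mu_0=\rho$ and
$$\frac{\mu_\varepsilon-\rho}\varepsilon=(1-\mathcal L_\varepsilon)^{-1}\,\frac{(\mathcal L_\varepsilon-\mathcal L)\rho}\varepsilon.$$
The last factor tends to $\mathcal B_1\rho$ in every $\mathcal H^{-s}$. Take $0<s_0<s_1<1$. By (4) and the resolvent identity, $(1-\mathcal L_\varepsilon)^{-1}\to(1-\mathcal L)^{-1}$ as operators from $\mathcal H_0^{-s_0}$ to $\mathcal H_0^{-s_1}$. So the quotient converges. ∎

**Corollary C.** Let $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$. For nonzero $\mathbf k\in\{-1,0,1\}^d$, define the positive definite matrix
$$C_{\mathbf k}=4^{-|\mathbf k|^2}\Big(\frac{1-\wp}{d-1}\big(|\mathbf k|^2I-\mathbf k\mathbf k^\top\big)+\wp\,\mathbf k\mathbf k^\top\Big).$$
The flow has drift $X_0=0$. Its diffusion fields are $\cos(\mathbf k\cdot x)\,C_{\mathbf k}^{1/2}\mathbf e_j$ and $\sin(\mathbf k\cdot x)\,C_{\mathbf k}^{1/2}\mathbf e_j$.

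The algebra $\mathfrak g$ contains $\cos x_i\,\partial_j$ and $\sin x_i\,\partial_j$ for all $i,j$. Hence it contains $\partial_j=[\cos x_j\,\partial_j,\sin x_j\,\partial_j]$. These fields give (N1) and (N2).

The Itô–Stratonovich correction vanishes. So a tangent vector $v$ evolves as a martingale with covariance $\sum_{\mathbf k}(\mathbf k\cdot v)^2C_{\mathbf k}$. The weights $4^{-|\mathbf k|^2}$ are proportional to the product law with marginals $(\frac16,\frac23,\frac16)$. The fourth moments of this law are those of an isotropic Gaussian. For $|v|=1$, the covariance therefore has trace $c(d+2)$ and radial component $c(1+2\wp)$, for a constant $c>0$. Itô's formula gives
$$\Lambda(p)=\frac{cp}2\big(d-4\wp+p(1+2\wp)\big),\qquad D=\frac{d-4\wp}{1+2\wp}\in(0,d),$$
as in the isotropic model [LJ, FGV].

By Theorem A(c), $\mathcal N$ is closed and translation invariant. So its complexification is the closed span of the characters it contains. If it contains $e^{\mathrm i\mathbf n\cdot x}$ with $n_j\ne0$, then applying $e^{\pm\mathrm ix_i}\partial_j$ shows that it contains the characters at all neighbours of $\mathbf n$. The graph $\mathbb Z^d\setminus0$ is connected and $\mathcal N$ is proper. So $\mathcal N$ contains only constants. ∎

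**Corollary E.** Choose finitely many divergence-free fields whose 1-jets span all divergence-free 1-jets at every point. They satisfy (N2), and they satisfy (N1) near the diagonal. By compactness, finitely many further divergence-free fields give (N1) everywhere.

The flow with these diffusion fields and no drift has $\Lambda(0)=\Lambda(-d)=0$. By (S1), (S2) and compactness, $\inf_{v\in SM}\mathbb P(|Tf^1v|>2)>0$. So $\Lambda(p)>0$ for large $p$. Since $\Lambda$ is analytic and convex, the flow is chaotic with $D=d$. Fix $0<s_0<s_1<d/2$ with $s_1-s_0=r$.

The conditions (Mix), $\Gamma(s_0)<0$ and $\Gamma(s_1)<0$ together persist in convergent families. For (Mix), this follows from Proposition 2. The other two are equivalent to strict inequalities at a finite time. By convexity, they give $\Gamma<0$ on $[s_0,s_1]$.

Append to the prescribed list the first $j$ terms of a typical independent sample from the law of $f^1$. By the strong law of large numbers, the uniform measures on these lists converge weakly to the law of $f^1$, with all moments of all $C^k$ norms bounded. By Skorokhod's representation theorem, they are the laws of a convergent family. So the hypotheses of Theorem D hold for large $j$. The same persistence shows that they hold for all nearby tuples. ∎
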